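\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{amscd}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{ques}[theo]{Question}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\mk}{\mathrm k}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\colim}{\operatorname{colim}}
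\newcommand{\id}{\operatorname{id}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dq}{/\!\!/}
\newcommand{\xto}{\xrightarrow}

\title{Nagata compactification for homotopically finite DG categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a noncommutative version of Nagata's compactification theorem. Over an arbitrary field, every homotopically finitely presented DG category is Morita equivalent to the quotient of $\Perf(\Lambda)$ by one object, where $\Lambda$ is a proper DG algebra. One can even take $\Lambda$ to be finite-dimensional, and the object to be given by an idempotent. Thus Kontsevich's compactification conjecture, which was disproved by Efimov, becomes true as soon as singularities at infinity are allowed.

The main step is to embed a homotopically finitely presented DG category fully faithfully into a finite cell one, whatever its Wall finiteness obstruction is. Over a perfect field this also gives a description of all derived quotients of finite-dimensional DG algebras.

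We also show that in characteristic zero the singularities at infinity cannot always be removed for Calabi--Yau DG categories, of any prescribed dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In derived noncommutative geometry a space over a field $\mk$ is given by a DG algebra $B,$ considered up to Morita equivalence. The DG category $\Perf(B)$ of perfect $B$-modules plays the role of the category of perfect complexes on this space \cite{KS, O1}. Every separated scheme of finite type gives an example \cite{BvdB}.

We start by recalling the finiteness conditions which are used in this setting.

\begin{defi}\cite{KS} A DG algebra $B$ is smooth if it is perfect as a bimodule over itself. It is proper if $\dim_{\mk}H^{\bullet}(B)<\infty.$\end{defi}

\begin{defi}\cite{TV}\label{def:hfp} 1) A DG category is finite cell if it has finitely many objects and its underlying graded category is freely generated by homogeneous morphisms $f_1,\dots,f_m,$ where $df_l$ lies in the subcategory generated by $f_1,\dots,f_{l-1}.$ A finite cell DG algebra is a finite cell DG category with one object.

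2) A DG algebra is homotopically finitely presented (hfp) if it is a homotopy retract of a finite cell DG algebra. A DG category is hfp if its Morita equivalence class contains an hfp DG algebra.\end{defi}

To\"en and Vaqui\'e \cite{TV} showed that hfp DG algebras are smooth, and that smooth and proper DG algebras are hfp. One regards the hfp DG categories as smooth noncommutative varieties which need not be complete. It is then natural to try to complete them.

\begin{defi}\label{def:comp} A categorical compactification of a DG category $\cB$ consists of a proper DG algebra $\Lambda,$ an object $K\in\Perf(\Lambda),$ and a Morita equivalence between $\cB$ and the DG quotient $\Perf(\Lambda)/\langle K\rangle.$ The compactification is smooth if $\Lambda$ is smooth.\end{defi}

Here $\langle K\rangle$ is the thick subcategory generated by $K.$ It stands for the category of complexes supported at infinity.

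A smooth variety in characteristic zero is compactified in two steps. Nagata's theorem \cite{Nag} embeds it into a complete variety, and Hironaka's theorem removes the singularities which appear at infinity. Kontsevich conjectured, and To\"en asked, whether similarly every hfp DG category has a smooth compactification. Efimov proved that for a separated scheme $Y$ of finite type over a field of characteristic zero the DG category $D^b_{coh}(Y)$ is hfp and has a smooth compactification \cite[Theorems 1.4 and 1.8]{E1}. Later he found that the general statement is false.

\begin{theo}\label{th:E_counter}\cite{E2} Over a field of characteristic zero there is an hfp DG category which has no smooth categorical compactification.\end{theo}

In \cite{E2} this is interpreted as a failure of noncommutative resolution of singularities. However, the obstruction used there comes from the Hodge-to-de Rham degeneration for smooth and proper DG categories, and it says nothing about the first of the two steps. So the following question remains.

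\begin{ques}\label{q:Nagata} Does every hfp DG category have a categorical compactification?\end{ques}

The closest result we know is Efimov's version of the Wall finiteness obstruction.

\begin{theo}\label{th:E_Wall}\cite{E3} An hfp DG category $\cB$ is Morita equivalent to a finite cell one if and only if the class of the diagonal bimodule lies in the image of
$$K_0(\cB)\otimes K_0(\cB^{op})\to K_0(\cB\otimes\cB^{op}).$$
In this case $\cB$ has a smooth compactification with a full exceptional collection.\end{theo}

This condition on the diagonal is restrictive. It fails for an elliptic curve, and it fails for every DG category as in Theorem \ref{th:E_counter}.

We answer Question \ref{q:Nagata} positively, over any field. For a DG algebra $\Lambda$ and a closed idempotent $e\in\Lambda^0$ we denote by $\Lambda\dq e$ the derived quotient (see \cite{BCL}). This is the endomorphism DG algebra of the object $\Lambda$ in $\Perf(\Lambda)/\langle e\Lambda\rangle.$ A DG algebra is called finite-dimensional if its underlying vector space is finite-dimensional.

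\begin{theo}\label{th:main} Let $B$ be an hfp DG algebra over a field $\mk.$ Then $B$ is quasi-isomorphic to $\Lambda\dq e$ for some finite-dimensional DG algebra $\Lambda$ and some closed idempotent $e\in\Lambda^0.$ In particular, every hfp DG category has a categorical compactification.

Moreover, $\Lambda$ can be chosen so that $\Perf(\Lambda)$ is a full subcategory of a proper DG category with a full exceptional collection.\end{theo}

We deduce Theorem \ref{th:main} from an embedding theorem. It says that the obstruction of Theorem \ref{th:E_Wall} can always be killed by adding objects.

\begin{theo}\label{th:embedding} For any hfp DG algebra $B$ there is a finite cell DG category $\cT$ with two objects, and a semi-free finitely generated $\cT$-module $X,$ such that $\End_{\cT}(X)$ is quasi-isomorphic to $B.$ In particular, $\Perf(B)$ embeds fully faithfully into $\Perf(\cT).$\end{theo}

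Recall that a categorical resolution of a proper DG algebra $\Lambda$ is a fully faithful embedding of $\Perf(\Lambda)$ into a smooth and proper DG category \cite{KL}. The compactifications in Theorem \ref{th:main} do have categorical resolutions. Together with Theorem \ref{th:E_counter}, this shows where the commutative argument breaks down: a resolution cannot in general be chosen to leave the smooth open part unchanged.

\begin{cor}\label{cor:strong} Over a field of characteristic zero there is a finite-dimensional DG algebra $\Lambda$ with a closed idempotent $e$ such that

1) the DG algebra $\Lambda\dq e$ is smooth;

2) $\Lambda$ has a categorical resolution;

3) no categorical resolution $\Perf(\Lambda)\to\cC$ induces a Morita equivalence $\Perf(\Lambda)/\langle e\Lambda\rangle\to\cC/\langle K\rangle,$ for any object $K\in\cC.$\end{cor}

Theorem \ref{th:main} can be turned into a criterion.

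\begin{theo}\label{th:criterion} Let $B$ be a DG algebra over a perfect field. The following are equivalent:

(i) $B$ is Morita equivalent to $\Lambda\dq e,$ where $\Lambda$ is finite-dimensional;

(ii) $\Perf(B)$ embeds fully faithfully into $\Perf(\cA),$ where $\cA$ is hfp;

(iii) the same holds with $\cA$ finite cell;

(iv) the same holds with $\cA=D^b_{coh}(Z)/\langle K\rangle,$ where $Z$ is a smooth projective variety and $K$ is a single object.\end{theo}

In particular, we get compactifications of a new kind for categories of geometric origin.

\begin{cor}\label{cor:schemes} Let $Y$ be a separated scheme of finite type over a field of characteristic zero. Then each of the DG categories $D^b_{coh}(Y)$ and $\Perf(Y)$ is Morita equivalent to a derived quotient of a finite-dimensional DG algebra.\end{cor}

One might hope that smooth compactifications exist at least for Calabi--Yau categories. We show that this is not so.

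\begin{theo}\label{th:CY} Let $\mk$ be a field of characteristic zero and $n\in\Z.$ Then there is an hfp $n$-Calabi--Yau DG algebra over $\mk$ which has no smooth categorical compactification.\end{theo}

\begin{remark} Theorem \ref{th:main} does not extend to all smooth DG algebras. Indeed, by Drinfeld's construction of the DG quotient \cite{D}, a DG algebra which has a compactification has cohomology of at most countable dimension. This excludes the smooth algebra $\mk(x)$ when $\mk$ is uncountable. We do not know whether every DG algebra with countable-dimensional cohomology has a compactification.\end{remark}

Let us explain how the proof goes. Let $B$ be an hfp DG algebra. The first step is to show that $B[x^{\pm1}]$ is quasi-isomorphic to a finite cell DG algebra. This is the algebraic form of Mather's theorem \cite{M} that the product of a finitely dominated space with a circle has finite homotopy type.

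The functor $\Perf(B)\to\Perf(B[x^{\pm1}])$ is not full, and the second step is to correct this. As in the work of Kuznetsov and Lunts \cite{KL, L}, we remove the extra morphisms by gluing. The point is to do it using only pieces with zero class in $K_0.$ We glue $B[x^{\pm1}]$ and $B[y^{\pm1}]$ along the bimodule given by the cross
$$\{(x-1)(y-1)=0\}\subset\mathbb G_m\times\mathbb G_m.$$
The cross is a principal divisor, and therefore the gluing is still finite cell. A function on the cross is the sum of a function of $x$ and a function of $y,$ uniquely up to a constant, and therefore the gluing contains $B.$

The third step is to compactify the finite cell DG category $\cT$ by a truncated Rees construction $\cE.$ The compactification of $B$ is then the subcategory of $\Perf(\cE)$ generated by the objects at infinity and a lift of the module $X.$

Up to Morita equivalence, the finite cell models in the first two steps and the compactification of $\cT$ could also be obtained from Theorem \ref{th:E_Wall}. An underived predecessor of the Rees construction that we use is due to Neeman, Ranicki and Schofield \cite{NRS}. We give direct proofs, so that nothing below depends on Theorem \ref{th:E_Wall}.

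The plan of the paper is the following.

In Section \ref{sec:prelim} we fix the notation and state the results of Thomason and Neeman which we need.

In Section \ref{sec:loc} we prove three lemmas on localizations.

In Section \ref{sec:Laurent} we construct a finite cell model of $B[x^{\pm1}].$

Section \ref{sec:gluing} contains the proof of Theorem \ref{th:embedding}.

In Section \ref{sec:comp} we construct the compactifications. There we prove Theorems \ref{th:main} and \ref{th:criterion} and their corollaries.

In Section \ref{sec:CY} we prove Theorem \ref{th:CY}.

\section{Preliminaries on DG categories}
\label{sec:prelim}

We refer to \cite{Ke1} for DG categories and their derived categories, to \cite{D} for DG quotients, and to \cite{H} for the model structure on DG algebras. All DG categories are $\Z$-graded and linear over a field $\mk,$ and $\otimes$ means $\otimes_{\mk}.$ Modules are right modules.

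For a small DG category $\cA$ we write $\cA(a,b)$ for the complex of morphisms from $a$ to $b,$ and $h_a=\cA(-,a)$ for a representable module. We have full triangulated subcategories
$$D_{fg}(\cA)\subset D_{perf}(\cA)\subset D(\cA).$$
The first one is the smallest strictly full triangulated subcategory which contains all $h_a,$ and the second one is its closure under direct summands. The objects of $D_{fg}(\cA)$ are, up to isomorphism, the {\it semi-free finitely generated} modules, that is, the finite iterated extensions of shifts of the $h_a.$ We denote by $\Perf(\cA)$ the DG category of h-projective modules which lie in $D_{perf}(\cA).$ The same terminology is used for bimodules.

A DG functor $\Phi:\cA\to\cB$ gives the extension of scalars $\Phi_!:D(\cA)\to D(\cB)$ and its right adjoint, the restriction $\Phi_*.$

A triangulated subcategory is {\it dense} if every object of the ambient category is a direct summand of one of its objects.

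\begin{theo}\label{th:Thomason}\cite{Th} Let $T'$ be a strictly full dense triangulated subcategory of an essentially small triangulated category $T.$ An object of $T$ belongs to $T'$ if and only if its class lies in the image of $K_0(T')\to K_0(T).$\end{theo}

We will only use the following special case: a perfect module with zero class in $K_0$ lies in $D_{fg}.$

For a set $\cS$ of perfect $\cA$-modules we denote by $\langle\cS\rangle\subset D_{perf}(\cA)$ the thick subcategory generated by $\cS,$ and by $\operatorname{Loc}(\cS)\subset D(\cA)$ the localizing one.

\begin{theo}\label{th:Neeman}\cite[Theorem 2.1]{N} The functor $D_{perf}(\cA)/\langle\cS\rangle\to D(\cA)/\operatorname{Loc}(\cS)$ is fully faithful.\end{theo}

Finally, let $F$ be a finite cell DG algebra with generators $f_1,\dots,f_m.$ The kernel $\Omega_F$ of the multiplication map $F\otimes F\to F$ is a semi-free bimodule with the basis $f_l\otimes1-1\otimes f_l.$ Hence
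\begin{equation}\label{eq:R_0}R_0:=\Cone(\Omega_F\to F\otimes F)\end{equation}
is a semi-free finitely generated resolution of the diagonal bimodule.

\section{Localizations}
\label{sec:loc}

\begin{defi} Let $\Phi:\cA\to\cB$ be a DG functor and $\cS$ a set of perfect $\cA$-modules. We say that $\Phi$ is a localization at $\cS$ if $\Phi_!$ annihilates $\cS$ and the induced functor
$$D_{perf}(\cA)/\langle\cS\rangle\to D_{perf}(\cB)$$
is fully faithful with dense image.\end{defi}

In this case the universal property of the DG quotient gives a fully faithful quasi-functor $\Perf(\cA)/\langle\cS\rangle\to\Perf(\cB),$ which is a Morita equivalence. In particular, the endomorphism DG algebra of an object $M$ of the quotient is quasi-isomorphic to that of $\Phi_!M.$

\begin{lemma}\label{lem:telescope} Let $\Phi:\cA\to\cB$ be a DG functor which is surjective on objects. Let $\Sigma$ be a set of closed morphisms of degree zero in $\cA$ which become invertible in $H^0(\cB).$ Suppose that for each $a\in\cA$ there is a sequence
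$$a=a_0\to a_1\to a_2\to\dots$$
of morphisms from $\Sigma,$ such that for all $b\in\cA$ the map
\begin{equation}\label{eq:telescope}\colim_n H^{\bullet}\cA(b,a_n)\to\colim_n H^{\bullet}\cB(\Phi b,\Phi a_n)\cong H^{\bullet}\cB(\Phi b,\Phi a)\end{equation}
is bijective. Then $\Phi$ is a localization at the set $\cS$ of cones of morphisms from $\Sigma.$\end{lemma}

\begin{proof} Clearly, $\Phi_!$ annihilates $\cS.$ Consider the commutative square of DG modules
$$\begin{CD}
h_a @>>> \Phi_*h_{\Phi a}\\
@VVV @VVV\\
\colim_n h_{a_n} @>>> \colim_n\Phi_*h_{\Phi a_n}.
\end{CD}$$
By the assumptions, the right arrow and the bottom arrow are quasi-isomorphisms. So the cone of the top arrow is isomorphic in $D(\cA)$ to $\colim_n\Cone(h_a\to h_{a_n}).$ A sequential colimit of DG modules is a homotopy colimit, hence this cone lies in $\operatorname{Loc}(\cS).$

By adjunction, $\Phi_*h_{\Phi a}$ is right orthogonal to $\operatorname{Loc}(\cS).$ It follows that
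$$\Hom_{D(\cA)/\operatorname{Loc}(\cS)}(h_b,h_a[i])\cong\Hom_{D(\cA)}(h_b,\Phi_*h_{\Phi a}[i])=H^i\cB(\Phi b,\Phi a).$$
This isomorphism is induced by $\Phi_!,$ because the top arrow is the adjunction unit. By Theorem \ref{th:Neeman}, the functor $D_{perf}(\cA)/\langle\cS\rangle\to D_{perf}(\cB)$ is fully faithful on the shifts of representable modules, hence fully faithful. Its image contains all representable modules, so it is dense.\end{proof}

\begin{lemma}\label{lem:invert} Let $A$ be a finite cell DG algebra and $s\in A^0$ a closed element. Denote by $C$ the cone of the left multiplication $s:A\to A.$ Then the endomorphism DG algebra of $A$ in $\Perf(A)/\langle C\rangle$ is quasi-isomorphic to a finite cell DG algebra.\end{lemma}

\begin{proof} We may compute this DG algebra in the Drinfeld quotient of the full subcategory with the objects $A$ and $C.$ This quotient is obtained by freely adjoining an endomorphism $\varepsilon$ of $C$ of degree $-1,$ with $d\varepsilon=\id_C.$ As a graded module, $C$ is free of rank two. Hence the endomorphism algebra of $A$ in the quotient is obtained from $A$ by freely adjoining the four matrix entries of $\varepsilon.$ With a suitable choice of signs these are elements $u,p,q,g$ of degrees $0,-1,-1,-2,$ and the equation $d\varepsilon=\id_C$ reads
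$$du=0,\quad dp=1-us,\quad dq=1-su,\quad dg=sp-qs.$$
So we obtain a finite cell DG algebra.\end{proof}

The next lemma produces finite-dimensional compactifications. We call a DG category finite-dimensional if it has finitely many objects and all its complexes of morphisms are finite-dimensional.

\begin{lemma}\label{lem:sub} Let $\cE$ be a finite-dimensional DG category, and let $K$ and $\tilde X$ be semi-free finitely generated $\cE$-modules. Suppose that $\Phi:\cE\to\cT$ is a localization at $K.$ Put
$$\Lambda:=\End_{\cE}(\tilde X\oplus K),$$
and denote by $e\in\Lambda$ the projector onto $K.$ Then $\Lambda$ is finite-dimensional, and $\Lambda\dq e$ is quasi-isomorphic to $\End_{\cT}(\Phi_!\tilde X).$\end{lemma}

\begin{proof} The first assertion is clear. The module $\tilde X\oplus K$ identifies $D_{perf}(\Lambda)$ with the subcategory $\langle\tilde X,K\rangle\subset D_{perf}(\cE),$ and $e\Lambda$ corresponds to $K.$ The functor
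$$\langle\tilde X,K\rangle/\langle K\rangle\to D_{perf}(\cE)/\langle K\rangle$$
is fully faithful. Indeed, if $M\in\langle\tilde X,K\rangle$ and a morphism $M'\to M$ has its cone in $\langle K\rangle,$ then $M'\in\langle\tilde X,K\rangle.$ So the two quotients are computed by the same roofs.

We get a fully faithful quasi-functor $\Perf(\Lambda)/\langle e\Lambda\rangle\to\Perf(\cT).$ It takes $\Lambda$ to $\Phi_!(\tilde X\oplus K)\cong\Phi_!\tilde X,$ and the lemma follows.\end{proof}

\section{Laurent polynomials over a homotopically finite DG algebra}
\label{sec:Laurent}

We write $B[x^{\pm1}]=B\otimes\mk[x^{\pm1}],$ where $x$ is closed of degree zero.

\begin{prop}\label{prop:Mather} If a DG algebra $B$ is hfp, then $B[x^{\pm1}]$ is quasi-isomorphic to a finite cell DG algebra.\end{prop}

\begin{proof} We may assume that $B$ is cofibrant. Since all DG algebras are fibrant, there are a finite cell DG algebra $F$ and homomorphisms
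$$B\xto{i}F\xto{r}B$$
such that $ri$ is homotopic to the identity. Put $\pi:=ir:F\to F.$ Then $r\pi$ is homotopic to $r.$ Further, $H^{\bullet}(\pi)$ is an idempotent, and $r$ induces an isomorphism
\begin{equation}\label{eq:colim_pi}\colim\big(H^{\bullet}(F)\xto{\pi}H^{\bullet}(F)\xto{\pi}\dots\big)\cong H^{\bullet}(B).\end{equation}

{\it Step 1: a finite cell model of the skew polynomial algebra.} Denote by $F_{\pi}$ the bimodule $F$ with the usual left action and with the right action through $\pi.$ Let $x\in F_{\pi}$ be the element $1.$ Then the tensor algebra of $F_{\pi}$ is
$$T_F(F_{\pi})=\bigoplus\limits_{n\geq0}Fx^n,\qquad xa=\pi(a)x\quad\text{for }a\in F.$$
Put $R:=F_{\pi}\otimes_FR_0,$ where $R_0$ is the resolution \eqref{eq:R_0}. This is an extension of scalars of $R_0,$ so it is a semi-free finitely generated bimodule. Therefore
$$A:=T_F(R)$$
is a finite cell DG algebra. We denote by $s\in R$ the closed element $x\otimes(1\otimes1).$

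The map $R_0\to F$ is a homotopy equivalence of left $F$-modules. Hence so is the map $R\to F_{\pi},$ and both $R$ and $F_{\pi}$ are h-projective on the left. It follows by induction on $n$ that $R^{\otimes_Fn}\to F_{\pi}^{\otimes_Fn}$ is a quasi-isomorphism of h-projective left modules. Thus
\begin{equation}\label{eq:H(A)}H^{\bullet}(A)=\bigoplus\limits_{n\geq0}H^{\bullet}(F)s^n,\qquad sa=\pi(a)s\quad\text{for }a\in H^{\bullet}(F).\end{equation}

{\it Step 2: a homomorphism to $B[x^{\pm1}].$} For homomorphisms $\alpha,\beta:F\to B$ we denote by ${}_{\alpha}B_{\beta}$ the corresponding $F$-bimodule. By adjunction,
\begin{equation}\label{eq:adj}\Hom_{F\text{-}F}(R,{}_rB_r)=\Hom_{F\text{-}F}(R_0,{}_{r\pi}B_r).\end{equation}
The bimodule $\Omega_F$ corepresents derivations. So a closed morphism $R_0\to{}_{r\pi}B_r$ of degree zero with $1\otimes1\mapsto1$ is the same as a derivation $h:F\to{}_{r\pi}B_r$ of degree $-1$ such that
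$$dh+hd=r\pi-r.$$
Such a derivation is exactly a right homotopy between $r\pi$ and $r,$ for the path object $B\otimes C^{\bullet}(\Delta^1;\mk)$ given by normalized cochains on the interval. It exists because $F$ is cofibrant and $r\pi$ is homotopic to $r.$

By \eqref{eq:adj} we get a closed morphism of bimodules $\gamma:R\to{}_rB_r$ with $\gamma(s)=1.$ Define a homomorphism of DG algebras
$$\psi:A\to B[x^{\pm1}],\qquad\psi|_F=r,\quad\psi|_R=\gamma\cdot x.$$
On cohomology it is given by $as^n\mapsto r(a)x^n.$

{\it Step 3: inverting $s.$} We apply Lemma \ref{lem:telescope} to $\psi,$ with $\Sigma=\{s\}.$ By \eqref{eq:H(A)}, the left multiplication by $s$ takes $as^n$ to $\pi(a)s^{n+1}.$ Hence
$$\colim\big(H^{\bullet}(A)\xto{s}H^{\bullet}(A)\xto{s}\dots\big)=\bigoplus\limits_{m\in\Z}\colim\big(H^{\bullet}(F)\xto{\pi}H^{\bullet}(F)\xto{\pi}\dots\big).$$
Here the element $as^n$ of the $j$-th term belongs to the summand with $m=n-j.$ The map \eqref{eq:telescope} takes it to $r(a)x^{n-j}.$ By \eqref{eq:colim_pi}, this map is bijective.

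So $\psi$ is a localization at the cone $C$ of $s.$ It follows that $B[x^{\pm1}]$ is quasi-isomorphic to the endomorphism DG algebra of $A$ in $\Perf(A)/\langle C\rangle.$ It remains to apply Lemma \ref{lem:invert}.\end{proof}

\section{Gluing along a cross}
\label{sec:gluing}

Let $D_1$ and $D_2$ be DG algebras and $M$ a $D_2$-$D_1$-bimodule. Their {\it gluing} \cite{KL, O1} is the DG category with two objects $1$ and $2,$ and with the complexes of morphisms
$$\Hom(1,1)=D_1,\quad\Hom(2,2)=D_2,\quad\Hom(1,2)=M,\quad\Hom(2,1)=0.$$

\begin{lemma}\label{lem:gluing} Suppose that $D_1$ and $D_2$ are quasi-isomorphic to finite cell DG algebras, and that $M\in D_{fg}(D_2^{op}\otimes D_1).$ Then the gluing is quasi-equivalent to a finite cell DG category with two objects.\end{lemma}

\begin{proof} Finite cell DG algebras are cofibrant, so there are quasi-isomorphisms $D_i'\to D_i$ with $D_i'$ finite cell. The restriction of scalars is an equivalence between the derived categories of bimodules, and it identifies the subcategories $D_{fg}.$ Hence there is a quasi-isomorphism $M'\to M,$ where $M'$ is a semi-free finitely generated $D_2'$-$D_1'$-bimodule.

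The gluing of $D_1'$ and $D_2'$ along $M'$ maps to the original gluing by a quasi-equivalence. It is finite cell: we list first the generators of $D_1'$ and $D_2',$ and then a basis of $M'$ in the order given by the filtration.\end{proof}

We put
$$N:=\mk[x^{\pm1},y^{\pm1}]/\big((x-1)(y-1)\big),$$
and denote by $\cL$ the gluing of $\mk[x^{\pm1}]$ and $\mk[y^{\pm1}]$ along $N.$ The element $1\in N$ is a morphism from the first object to the second one. Consider its cone
$$X_0:=\Cone(h_1\xto{1}h_2).$$

\begin{lemma}\label{lem:exceptional} The unit map $\mk\to\End_{\cL}(X_0)$ is a quasi-isomorphism.\end{lemma}

\begin{proof} There are no morphisms from $h_2$ to $h_1.$ Hence $\End_{\cL}(X_0)$ is isomorphic to the complex
$$\mk[x^{\pm1}]\oplus\mk[y^{\pm1}]\to N,\qquad(f,g)\mapsto f(x)-g(y),$$
placed in degrees $0$ and $1.$ We have a decomposition of vector spaces
$$N=\mk\oplus(x-1)\mk[x^{\pm1}]\oplus(y-1)\mk[y^{\pm1}].$$
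So the differential is surjective, and its kernel is spanned by $(1,1)=\id_{X_0}.$\end{proof}

\begin{proof}[Proof of Theorem \ref{th:embedding}] Consider the DG category $B\otimes\cL$ and the module $X:=B\otimes X_0$ over it. This module is the cone of a morphism between representable modules, and
$$\End_{B\otimes\cL}(X)=B\otimes\End_{\cL}(X_0).$$
By Lemma \ref{lem:exceptional}, this DG algebra is quasi-isomorphic to $B.$ A quasi-equivalence identifies the subcategories $D_{fg},$ so it suffices to show that $B\otimes\cL$ is quasi-equivalent to a finite cell DG category with two objects.

The DG category $B\otimes\cL$ is the gluing of $D_1=B[x^{\pm1}]$ and $D_2=B[y^{\pm1}]$ along $M=B\otimes N.$ By Proposition \ref{prop:Mather}, both $D_1$ and $D_2$ are quasi-isomorphic to finite cell DG algebras.

Consider the $D_2$-$D_1$-bimodule $P:=B\otimes\mk[x^{\pm1},y^{\pm1}].$ It is the extension of scalars of the diagonal $B$-bimodule along $B^{op}\otimes B\to D_2^{op}\otimes D_1.$ Since $B$ is hfp, it is smooth, and therefore $P$ is perfect. The exact sequence of bimodules
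$$0\to P\xto{(x-1)(y-1)}P\to M\to0$$
shows that $M$ is perfect, and that its class in $K_0(D_2^{op}\otimes D_1)$ is zero. By Theorem \ref{th:Thomason}, we have $M\in D_{fg}(D_2^{op}\otimes D_1).$ Now Lemma \ref{lem:gluing} finishes the proof.\end{proof}

\section{The construction of a categorical compactification}
\label{sec:comp}

\subsection{Finite cell DG categories}

The following statement is a form of the last assertion of Theorem \ref{th:E_Wall}.

\begin{prop}\label{prop:Rees} Let $\cT$ be a finite cell DG category. Then there are a finite-dimensional DG category $\cE,$ a semi-free finitely generated $\cE$-module $K$ and a DG functor $\Phi:\cE\to\cT,$ such that

1) the representable modules form a full exceptional collection in $D_{perf}(\cE);$

2) $\Phi$ is a localization at $K;$

3) every object of $D_{fg}(\cT)$ is isomorphic to $\Phi_!\tilde X$ for some semi-free finitely generated $\cE$-module $\tilde X.$\end{prop}

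\begin{proof} Let $f_l:c_l\to a_l,$ $1\leq l\leq m,$ be the generators of $\cT,$ ordered as in Definition \ref{def:hfp}. We assign to them positive integer weights $w_l.$ The weight of a monomial is the sum of the weights of its letters, and the identity morphisms have weight zero. We choose the $w_l$ inductively, so that all the monomials in $df_l$ have weight less than $w_l.$ Fix a positive integer $w$ with $w\geq w_l$ for all $l.$

Denote by $\cT_n(a,b)\subset\cT(a,b)$ the span of the monomials of weight at most $n.$ This space is finite-dimensional, and it is zero for $n<0.$ We have
$$\cT_n\cdot\cT_{n'}\subset\cT_{n+n'},\qquad d(\cT_n)\subset\cT_{n-1}.$$
Define a DG category $\cR$ whose objects are the pairs $(a,j)$ with $a\in\cT$ and $j\geq0,$ by putting
$$\cR((a,i),(b,j)):=\cT_{j-i}(a,b).$$
We have a DG functor $\Psi:\cR\to\cT,$ $(a,j)\mapsto a.$ Let $\cE\subset\cR$ be the full subcategory of the objects with $j\leq w,$ and let $\Phi$ be the restriction of $\Psi.$

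The DG category $\cE$ is finite-dimensional. The space $\cT_0(a,b)$ equals $\mk$ for $a=b$ and is zero otherwise. Thus, ordering the objects by $j,$ we get 1).

We now prove 2). For $j\geq1$ the identity of $a$ gives a closed morphism $t_{a,j}:(a,j-1)\to(a,j).$ It induces an injective map of representable $\cR$-modules, so its cone is quasi-isomorphic to
$$G_{a,j}:=h_{(a,j)}/h_{(a,j-1)}.$$
The complex $G_{a,j}(b,i)$ has zero differential. The monomials $b\to a$ of weight exactly $j-i$ form its basis. Denote by $\cG\subset D_{perf}(\cR)$ the thick subcategory generated by all $G_{a,j}$ with $j\geq1.$ Since $\colim_j\cT_{j-i}(b,a)=\cT(b,a),$ Lemma \ref{lem:telescope} shows that $\Psi$ is a localization at $\cG.$

We put
$$K:=\bigoplus\limits_{a\in\cT}\bigoplus\limits_{j=1}^{w}\Cone(t_{a,j}),$$
and consider $D_{perf}(\cE)$ as a full subcategory of $D_{perf}(\cR)$ via the extension of scalars. It remains to show that the functor
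\begin{equation}\label{eq:compare}D_{perf}(\cE)/\langle K\rangle\to D_{perf}(\cR)/\cG\end{equation}
is an equivalence.

Denote by $S_{a,j}$ the one-dimensional quotient of $h_{(a,j)}$ supported at the object $(a,j).$ Let $j>w.$ If $a_l=a,$ then $f_l$ is a morphism $(c_l,j-w_l)\to(a,j)$ in $\cR,$ and $j-w_l\geq1.$ The composition with $f_l$ defines a morphism of graded modules
$$G_{c_l,j-w_l}[-\deg f_l]\to G_{a,j}.$$
It is closed, because the differentials of both modules vanish. Every monomial of positive weight with target $a$ can be written uniquely as $f_l\circ\mu,$ where $a_l=a$ and $\mu$ is a monomial. Hence for $j>w$ we have an exact sequence of DG modules
\begin{equation}\label{eq:last_letter}0\to\bigoplus\limits_{l:\,a_l=a}G_{c_l,j-w_l}[-\deg f_l]\to G_{a,j}\to S_{a,j}\to0.\end{equation}

In particular, the modules $S_{a,j}$ with $j>w$ lie in $\cG.$ Let $\cS\subset\cG$ be the thick subcategory which they generate. It follows from \eqref{eq:last_letter} by induction on $j$ that $\cG$ is generated by $\cS$ and $K.$ Since $D_{perf}(\cR)$ is generated by $\cG$ and the modules $h_{(a,0)},$ it is also generated by $\cS$ and $D_{perf}(\cE).$ Finally, for $i\leq w<j$ we have
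$$\Hom^{\bullet}(h_{(b,i)},S_{a,j})=S_{a,j}(b,i)=0.$$
Therefore we have a semi-orthogonal decomposition
$$D_{perf}(\cR)=\langle\cS,D_{perf}(\cE)\rangle.$$
So the functor $D_{perf}(\cE)\to D_{perf}(\cR)/\cS$ is an equivalence. It identifies $\langle K\rangle$ with $\cG/\cS.$ Hence \eqref{eq:compare} is an equivalence, which proves 2).

By 2), the essential image of $\Phi_!:D_{perf}(\cE)\to D_{perf}(\cT)$ is a triangulated subcategory. It contains the representable modules, hence it contains $D_{fg}(\cT).$ A triangulated category generated by an exceptional collection is idempotent complete, so $D_{perf}(\cE)=D_{fg}(\cE)$ by 1). This proves 3).\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{th:main}] Take $\cT$ and $X$ as in Theorem \ref{th:embedding}, so that $\End_{\cT}(X)$ is quasi-isomorphic to $B.$ Take $\cE,$ $K$ and $\Phi$ as in Proposition \ref{prop:Rees}, and choose a semi-free finitely generated $\cE$-module $\tilde X$ with $\Phi_!\tilde X\cong X.$ By Lemma \ref{lem:sub}, the DG algebra $\Lambda=\End_{\cE}(\tilde X\oplus K)$ is finite-dimensional, and $\Lambda\dq e$ is quasi-isomorphic to $B.$

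The object $\Lambda$ generates $\Perf(\Lambda)/\langle e\Lambda\rangle,$ so this quotient is Morita equivalent to $B.$ Thus the pair $(\Lambda,e\Lambda)$ is a categorical compactification. By construction, $\Perf(\Lambda)$ embeds fully faithfully into $\Perf(\cE),$ which is proper and has a full exceptional collection.\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strong}] Apply Theorem \ref{th:main} to an hfp DG algebra $B$ which has no smooth compactification (Theorem \ref{th:E_counter}). Then $\Lambda\dq e$ is hfp, hence smooth. A proper DG category with a full exceptional collection is smooth, and this gives 2). A Morita equivalence as in 3) would be a smooth compactification of $B.$\end{proof}

\begin{proof}[Proof of Theorem \ref{th:criterion}] We use that the quotient of an hfp DG category by one object is hfp \cite[Proposition 2.8]{E1}. In particular, this applies to the quotients of smooth and proper DG categories, and gives (iv)$\Rightarrow$(ii).

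(ii)$\Rightarrow$(iii) follows from Theorem \ref{th:embedding}.

(iii)$\Rightarrow$(iv). By Proposition \ref{prop:Rees}, the DG category $\cA$ is Morita equivalent to $\Perf(\cE)/\langle K\rangle.$ By a theorem of Orlov \cite[Theorem 5.8]{O1}, a proper DG category with a full exceptional collection is an admissible subcategory of $D^b_{coh}(Z)$ for some smooth projective variety $Z.$ We apply this to $\Perf(\cE).$ Its orthogonal is generated by one object $K',$ namely by the projection of a generator of $D^b_{coh}(Z).$ Then $\cA$ is Morita equivalent to $D^b_{coh}(Z)/\langle K\oplus K'\rangle.$

(iii)$\Rightarrow$(i). Let $X'\in D_{perf}(\cA)$ be the image of the module $B,$ and put $X:=X'\oplus X'[1].$ The endomorphism DG algebra of $X$ is Morita equivalent to $B.$ By Theorem \ref{th:Thomason}, we have $X\in D_{fg}(\cA).$ It remains to apply Proposition \ref{prop:Rees} and Lemma \ref{lem:sub}.

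(i)$\Rightarrow$(ii). This is the only place where we need $\mk$ to be perfect. By another theorem of Orlov \cite[Theorem 2.19]{O2}, for a finite-dimensional DG algebra $\Lambda$ over a perfect field there is a fully faithful embedding of $\Perf(\Lambda)$ into $\Perf(C),$ where $C$ is a smooth and proper DG algebra. As in the proof of Lemma \ref{lem:sub}, the induced functor
$$\Perf(\Lambda)/\langle e\Lambda\rangle\to\Perf(C)/\langle e\Lambda\rangle$$
is fully faithful. Its target is hfp.\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:schemes}] The DG category $D^b_{coh}(Y)$ is hfp by \cite[Theorem 1.4]{E1}. Its full subcategory $\Perf(Y)$ is Morita equivalent to a DG algebra by \cite[Theorem 3.1.1]{BvdB}. So both categories satisfy condition (ii) of Theorem \ref{th:criterion}.\end{proof}

\section{Calabi--Yau DG algebras without smooth compactifications}
\label{sec:CY}

In this section $\mk$ has characteristic zero. For a smooth DG algebra $A$ we denote by $\Delta_A$ the diagonal bimodule, and by $\Delta_A^!$ its derived dual over $A\otimes A^{op}.$ Recall that $A$ is $n$-Calabi--Yau if $\Delta_A^!\cong\Delta_A[-n].$

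We need a more precise form of Theorem \ref{th:E_counter}. For a DG algebra $A$ consider the composition
$$\theta_A:K_0(A\otimes A^{op})\xto{\ch}HH_{\bullet}(A)\otimes HH_{\bullet}(A^{op})\xto{\id\otimes\delta}HH_{\bullet}(A)\otimes HC^-_{\bullet}(A^{op}).$$
Here $\ch$ is the Chern character followed by the K\"unneth isomorphism, and $\delta$ is the boundary map from Hochschild homology to negative cyclic homology. The map $\theta_A$ is natural in each of the two tensor factors separately. That is, it commutes with the maps induced by any pair of homomorphisms $\alpha,\beta:A\to A'.$

\begin{theo}\label{th:obstruction}\cite{E2} 1) If a smooth DG algebra $A$ has a smooth categorical compactification, then $\theta_A([\Delta_A])=0.$

2) There is an hfp DG algebra $B$ with $\theta_B([\Delta_B])\neq0.$\end{theo}

\begin{lemma}\label{lem:tensor_hfp} Let $A$ be an hfp DG algebra and $M$ a cofibrant perfect $A$-bimodule. Then $T_A(M)$ is hfp.\end{lemma}

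\begin{proof} By \cite[Proposition 2.2]{TV}, a DG algebra is hfp if and only if the mapping space out of it commutes with filtered homotopy colimits. For a DG algebra $C,$ the homotopy fiber of $\Map(T_A(M),C)\to\Map(A,C)$ over a homomorphism $A\to C$ is the mapping space of $A$-bimodules $\Map_{A\text{-}A}(M,C).$ Both the base and the fibers commute with filtered homotopy colimits in $C.$ Hence so does the total space.\end{proof}

\begin{proof}[Proof of Theorem \ref{th:CY}] Take $B$ as in Theorem \ref{th:obstruction}. Let $U$ be the algebra of upper triangular $2\times2$ matrices. Denote by $e_1,e_2\in U$ the diagonal idempotents, and by $\chi_1,\chi_2:U\to\mk$ the two diagonal entries. Put $A:=B\otimes U.$ This DG algebra is Morita equivalent to the gluing of two copies of $B$ along the diagonal bimodule. A gluing of hfp DG categories along a perfect bimodule is hfp \cite[Section 5]{E1}, so $A$ is hfp.

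Let $\Theta$ be a cofibrant model of $\Delta_A^![n-1],$ and put $\Pi:=T_A(\Theta).$ By a theorem of Keller \cite[Theorem 4.8]{Ke2}, the DG algebra $\Pi$ is $n$-Calabi--Yau. By Lemma \ref{lem:tensor_hfp} it is hfp. We will show that $\theta_{\Pi}([\Delta_{\Pi}])\neq0.$

Let $\rho:\Pi\to A$ be the projection. The exact sequence
$$0\to\Pi\otimes_A\Theta\otimes_A\Pi\to\Pi\otimes_A\Pi\to\Pi\to0$$
shows that the extension of scalars along $\rho$ on both sides takes $[\Delta_{\Pi}]$ to
\begin{equation}\label{eq:class_Pi}[\Delta_A]+(-1)^n[\Delta_A^!]=[\Delta_B\otimes\Delta_U]+(-1)^n[\Delta_B^!\otimes\Delta_U^!].\end{equation}

Put $P_{ij}:=Ue_i\otimes e_jU.$ We have a projective resolution
$$0\to P_{12}\to P_{11}\oplus P_{22}\to\Delta_U\to0,$$
and the dual of the bimodule $P_{ij}$ is $P_{ji}.$ Hence
$$[\Delta_U]=[P_{11}]+[P_{22}]-[P_{12}],\qquad[\Delta_U^!]=[P_{11}]+[P_{22}]-[P_{21}].$$
Let us extend scalars along $\chi_1$ on the left and along $\chi_2$ on the right. This takes $P_{12}$ to $\mk,$ and the other $P_{ij}$ to zero. So it takes $[\Delta_U]$ to $-1$ and $[\Delta_U^!]$ to $0.$

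By \eqref{eq:class_Pi}, the extension of scalars along the two homomorphisms $(\id_B\otimes\chi_1)\rho$ and $(\id_B\otimes\chi_2)\rho$ from $\Pi$ to $B$ takes $[\Delta_{\Pi}]$ to $-[\Delta_B].$ By naturality, the element $\theta_{\Pi}([\Delta_{\Pi}])$ is mapped to $-\theta_B([\Delta_B])\neq0.$ Hence it is non-zero. By Theorem \ref{th:obstruction}, the DG algebra $\Pi$ has no smooth categorical compactification.\end{proof}

\end{document}
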